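\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\rSU}{{\mathrm{SU}}}
\newcommand{\rO}{{\mathrm O}}
\newcommand{\gothg}{{\mathfrak g}}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\cL}{{\mathcal L}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Gibbons' conjecture for Yang-Mills connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Yang-Mills connections on $\R^{n-4}\times\R^4$ which have Euclidean energy growth and whose curvature decays uniformly in the last four variables. In dimensions five and six, we prove that every such connection is pulled back from $\R^4,$ for any compact structure group. In dimensions nine and higher, we construct counterexamples with structure group $\rSU(2).$ In dimension five, the rigidity persists when the curvature is allowed to spread at any sublinear power rate.
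\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $G$ be a compact Lie group, with an invariant inner product on its Lie algebra $\gothg.$ A smooth $G$-connection $A$ on $\R^n,$ with curvature $F=F_A,$ is called a \emph{Yang-Mills connection} if
\begin{equation}\tag{YM}
D_A^*F_A=0.
\end{equation}
In dimension four, the solutions of finite energy extend over $S^4$ by Uhlenbeck's theorem \cite{Uhlenbeck}. They include the instantons, as well as the non-minimal solutions first found by Sibner, Sibner, and Uhlenbeck \cite{SSU}.

For $n>4,$ a solution of finite energy is flat \cite{Deser, Price}, and the least possible growth for the energy on balls is of order $R^{n-4}.$ The simplest solutions with this growth are pulled back from $\R^4$ by an orthogonal projection. These are the bubbles in the compactness theory of Tian \cite{Tian} and Naber and Valtorta \cite{NV}, and the building blocks in Brendle's gluing construction \cite{Brendle}. One would like to know whether they are the only entire solutions which concentrate near a plane of codimension four.

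For the Allen-Cahn equation, the corresponding question is \emph{Gibbons' conjecture}: a bounded entire solution which tends to $\pm1$ as $x_n\to\pm\infty,$ uniformly in the other variables, depends only on $x_n.$ This was proved in all dimensions by Barlow, Bass, and Gui \cite{BBG}, by Berestycki, Hamel, and Monneau \cite{BHM}, and by Farina \cite{Farina}. Without the uniformity one enters the realm of De Giorgi's conjecture; see \textit{e.g.} \cite{AC, Savin}. In codimension two, De Philippis, Halavati, and Pigati \cite{DHP} asked whether an entire solution of the self-dual abelian Higgs model with the energy density of one vortex must be two-dimensional, and proved this for $n\leq4.$

The Yang-Mills equation differs from these models in several ways. The sliding method is unavailable. There is no preferred length scale, so the width of the region carrying the curvature can vary from place to place, and the curvature decays only algebraically outside it. Finally, the four-dimensional solutions have not been classified, and many are unstable.

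The purpose of this paper is to treat the analogue of Gibbons' conjecture for (YM), which to our knowledge has not been addressed before. In contrast with the scalar case, the answer depends on the dimension.

\subsection{Statement of results}

Write $n=m+4$ and
$$z=(y,x)\in\R^m\times\R^4,\qquad r=|x|.$$
We say that $A$ \emph{splits} if it is gauge-equivalent to the pullback of a connection on $\R^4$ by $(y,x)\mapsto x.$ The pullback of a finite-energy solution has Euclidean energy growth,
\begin{equation}\tag{E}
\sup_{R\geq1}\,R^{4-n}\int_{B_R}|F|^2\,dz<\infty,
\end{equation}
and its curvature decays uniformly in the transverse directions:
\begin{equation}\tag{G}
\lim_{|x|\to\infty}\ \sup_{y\in\R^m}\,|x|^2|F(y,x)|=0.
\end{equation}
The exponent in (G) is the scale-invariant one. Our first theorem gives the converse in low dimensions.

\begin{thm}[Cf. Theorems \ref{thm:six} and \ref{thm:five}]\label{thm:intro1}
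Let $n=5$ or $6.$ Every Yang-Mills connection on $\R^n$ satisfying \emph{(E)} and \emph{(G)} splits.
\end{thm}

The structure group and the constant in (E) are arbitrary, and no stability or self-duality is assumed. Our second theorem shows that some restriction on the dimension is necessary.

\begin{thm}[Cf. Theorem \ref{thm:counter}]\label{thm:intro2}
For every $n\geq9,$ there exist Yang-Mills connections on $\R^n,$ with structure group $\rSU(2),$ which satisfy \emph{(E)} and \emph{(G)} and do not split. They can be taken arbitrarily close to the pullback of any given finite-energy solution on $\R^4$ which is neither self-dual nor anti-self-dual.
\end{thm}

In dimension five, the hypothesis (G) can be weakened considerably. For $0\leq\alpha\leq1,$ consider the condition
\begin{equation}\tag{$\mathrm G_\alpha$}
|x|^2|F(y,x)|\to0\qquad\text{as}\qquad\frac{|x|}{(1+|y|)^\alpha}\to\infty.
\end{equation}
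This allows the curvature to occupy a tube of width $|y|^\alpha,$ and reduces to (G) when $\alpha=0.$

\begin{thm}[Cf. Theorem \ref{thm:five}]\label{thm:intro3}
A Yang-Mills connection on $\R^5$ which satisfies \emph{(E)} and $(\mathrm G_\alpha),$ for some $\alpha<1,$ splits.
\end{thm}

The range of $\alpha$ is optimal (Remark \ref{rmk:alphaone}). We do not expect Theorem \ref{thm:intro3} to extend to dimension six, in view of Y. Li's singular Hermitian-Yang-Mills connection on $\C^3$ \cite{Li}, which resembles a family of instantons of size $|y|^{1/2}.$

Two questions are left open. We do not decide whether Theorem \ref{thm:intro1} holds in dimensions seven and eight. Nor do we decide whether, in Theorem \ref{thm:intro3}, it is enough for the blow-down to be a line, with no rate of convergence.

The rigidity theorems rest on the stress-energy tensor. Since the energy is conformally invariant in the four variables $x,$ the transverse trace of this tensor measures exactly the failure of $A$ to split. As a result, the second moment of the energy in the variable $x$ is nearly subharmonic in $y.$ Weighted identities of this kind were used by Waldron \cite{Waldron} for the four-dimensional Yang-Mills flow, and the second moment also appears in \cite{DHP}. In \S\ref{sec:stress} we derive a Liouville criterion from this observation. In \S\ref{sec:decay} we obtain the decay estimates needed to apply it, and in \S\ref{sec:splitting} we prove Theorems \ref{thm:intro1} and \ref{thm:intro3}.

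The counterexamples, constructed in \S\ref{sec:counter}, are obtained by exciting an unstable mode of a four-dimensional solution with a spherical wave in the variable $y.$ The idea of perturbing an unstable solution in additional variables is due to Dancer \cite{Dancer}, and small solutions of nonlinear Helmholtz equations were constructed by Guti\'errez \cite{Gutierrez}.

\section{The stress-energy tensor}\label{sec:stress}

\subsection{Conventions}

Greek indices refer to $\R^n,$ the index $i$ to $\R^m,$ and the indices $a,b$ to $\R^4.$ When $m=1,$ we use the index $0$ for $y.$ Repeated indices are summed. We write
$$|F|^2=\tfrac12\LA F_{\mu\nu},F_{\mu\nu}\RA,\qquad\LA z\RA=(1+|z|^2)^{1/2},\qquad\Delta=\pd_\mu\pd_\mu,$$
and regard $x$ also as the vector field $x^a\pd_a.$ Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty).$ Constants $C$ may depend on the connection.

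We shall use the standard interior estimates.

\begin{lemma}[Nakajima \cite{Nakajima}; see also \cite{Tian}, \S 2.2]\label{lemma:epsreg}
There exists $\epsilon_0>0,$ depending on $n$ and $G,$ as follows. Let $A$ solve \emph{(YM)} on $B_\rho(z).$ If $\rho^{4-n}\int_{B_\rho(z)}|F|^2\leq\epsilon_0,$ then
$$\rho^4|F(z)|^2\leq C\rho^{4-n}\int_{B_\rho(z)}|F|^2.$$
If $\rho^2|F|\leq C$ on $B_\rho(z),$ then $\rho^j|\nabla^jF(z)|\leq C_j\sup_{B_\rho(z)}|F|$ for each $j.$
\end{lemma}

\subsection{The transverse trace}

Define the symmetric tensors
$$Q_{\mu\nu}=2\LA F_{\mu\lambda},F_{\nu\lambda}\RA,\qquad S_{\mu\nu}=|F|^2\delta_{\mu\nu}-Q_{\mu\nu}.$$
Then $\operatorname{tr}Q=4|F|^2$ and
\begin{equation}\label{Qpositive}
0\leq Q(X,X)=2|\iota_XF|^2\leq2|X|^2|F|^2.
\end{equation}
By (YM) and the Bianchi identity, the stress-energy tensor $S$ is divergence-free. Hence, for any vector field $X,$
\begin{equation}\label{divergence}
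\pd_\mu\left(S_{\mu\nu}X^\nu\right)=S_{\mu\nu}\pd_\mu X^\nu.
\end{equation}
We call $q=Q_{ii}$ the \emph{excess density}. Because the variable $x$ has four components, we have
\begin{equation}\label{trace}
S_{aa}=4|F|^2-Q_{aa}=q.
\end{equation}

Note that $A$ splits if $q\equiv0.$ Indeed, in this case $F_{i\mu}=0.$ Trivialize the bundle by parallel transport along the rays $t\mapsto(ty,x).$ In the resulting gauge, $A_i=0$ and $\pd_iA_a=0.$

\subsection{A Liouville criterion}

The differential inequality in the following proof is of a type familiar from Karp \cite{Karp} and from the work on De Giorgi's conjecture \cite{AC}.

\begin{prop}\label{prop:liouville}
Let $A$ solve \emph{(YM)} on $\R^m\times\R^4,$ with $(1+r)|F|^2$ integrable on $K\times\R^4$ for each compact $K.$ Suppose that for some continuous function $t(R)>0,$ we have
\begin{equation}\label{liouville:tail}
\lim_{R\to\infty}\int_{|y|=R}\int_{r>t(R)}r|F|^2=0
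\end{equation}
and, for all large $R,$
\begin{equation}\label{liouville:moment}
\int_{R\leq|y|\leq2R}\int_{r\leq t(|y|)}r^2|F|^2\leq CR^2\log R.
\end{equation}
Then $A$ splits.
\end{prop}

\begin{proof}
Let
$$\mathcal E(R)=\int_{|y|\leq R}\int_{\R^4}q,\qquad M(R)=\int_{|y|=R}\int_{r\leq t(R)}r^2|F|^2.$$
Integrate (\ref{divergence}) over $\{|y|\leq R\},$ with $X=\chi(r/\tau)x,$ and let $\tau\to\infty.$ By (\ref{trace}), for almost every $R$ we obtain
$$\mathcal E(R)=\int_{|y|=R}\int_{\R^4}S(\nu,x),\qquad\nu=y/|y|.$$
Since $\nu\perp x,$ we have $S(\nu,x)=-Q(\nu,x).$ By (\ref{Qpositive}) and Cauchy-Schwarz,
$$|S(\nu,x)|\leq\sqrt{2q}\,r|F|\leq Cr|F|^2.$$
We use the first bound where $r\leq t(R)$ and the second elsewhere. In view of (\ref{liouville:tail}), this gives
$$\mathcal E(R)\leq\sqrt{2\,\mathcal E'(R)M(R)}+o(1).$$
If $q\not\equiv0,$ then $\mathcal E$ is eventually bounded below by a positive constant, so $\mathcal E^2\leq8\,\mathcal E'M$ for almost every large $R.$ Therefore
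$$\int^\infty\frac{dR}{M(R)}\leq8\int^\infty\frac{\mathcal E'}{\mathcal E^2}\,dR<\infty.$$
On the other hand, (\ref{liouville:moment}) and Cauchy-Schwarz give $\int_R^{2R}M^{-1}\geq c/\log R.$ The sum of these quantities over $R=2^k$ diverges, a contradiction.
\end{proof}

\section{Decay away from the axis}\label{sec:decay}

This section improves $(\mathrm G_\alpha)$ to a quantitative decay estimate. We assume throughout that $A$ satisfies (YM) and $(\mathrm G_\alpha),$ in one of two cases, and fix an exponent $\kappa$ accordingly:
\begin{align*}
(a)&\qquad n=6,\qquad\alpha=0,\qquad\qquad\ \ \kappa=3/5\\
(b)&\qquad n=5,\qquad1/3<\alpha<1,\quad\kappa=3/4.
\end{align*}
For a large constant $L\geq8,$ let
$$\omega=\frac{L\LA z\RA^\alpha}{r},\qquad\Omega=\{\omega\leq1\}.$$
Note that for $t\geq1,$
\begin{equation}\label{omegaray}
\omega(y,tx)\leq t^{\alpha-1}\omega(y,x).
\end{equation}

\subsection{The improved Kato inequality}

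We begin with a barrier argument, following R\aa de's four-dimensional proof \cite{Rade}.

\begin{lemma}\label{lemma:kato}
If $L$ is sufficiently large, then $|\nabla^jF|\leq C_j\,\omega^\kappa r^{-2-j}$ on $\Omega,$ for each $j\geq0.$
\end{lemma}

\begin{proof}
At a point where $F\neq0,$ choose an orthonormal basis in which $\nabla|F|$ is parallel to the first vector. For $j,k\geq2,$ the Yang-Mills and Bianchi equations read
$$\nabla_1F_{1j}=-\sum_{k\neq1,j}\nabla_kF_{kj},\qquad\nabla_1F_{jk}=\nabla_jF_{1k}-\nabla_kF_{1j}.$$
No component occurs twice on the right-hand sides. Hence $|\nabla_1F|^2\leq(n-2)\sum_{k\geq2}|\nabla_kF|^2,$ and
$$|\nabla F|^2\geq\frac{n-1}{n-2}\,\big|\nabla|F|\big|^2.$$
Combining this with the Bochner formula $\frac12\Delta|F|^2\geq|\nabla F|^2-c|F|^3,$ we find that
\begin{equation}\label{subsolution}
\Delta u\geq-c|F|u,\qquad\text{where}\quad u=|F|^\theta,\quad\theta=\frac{n-3}{n-2},
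\end{equation}
wherever $F\neq0.$ By $(\mathrm G_\alpha),$ we may take $L$ so large that $r^2|F|\leq1$ and $c\,r^2|F|<1/20$ on $\Omega.$

For a function $b=r^{-p}\LA z\RA^\beta,$ we compute
\begin{equation}\label{barrier}
\frac{\Delta b}{b}=\frac{p(p-2)}{r^2}+\frac{\beta}{\LA z\RA^2}\left(\beta+n-2-2p+\frac{2-\beta}{\LA z\RA^2}\right).
\end{equation}
Let $b_0=(\omega^\kappa r^{-2})^\theta.$ Up to a constant, this has the above form, with $(p,\beta)=(39/20,0)$ in case $(a)$ and $(p,\beta)=(11/6,\alpha/2)$ in case $(b).$ In case $(b),$ the bracket in (\ref{barrier}) is negative on $\Omega,$ since $\LA z\RA\geq r\geq8.$ Let also $b_1=r^{-1}\LA z\RA^{\beta_1},$ with $\beta_1>0$ small. Then both functions satisfy
$$\Delta b_k\leq-\tfrac1{20}r^{-2}b_k\quad\text{on }\Omega.$$

We have $u\leq b_0$ on $\pd\Omega.$ Since $u\leq r^{-2\theta}$ and $2\theta>1,$ we also have $u/b_1\to0$ at infinity in $\Omega.$ If $u/(b_0+\delta b_1)$ exceeded $1$ for some $\delta>0,$ it would therefore attain a positive interior maximum. This contradicts (\ref{subsolution}), because $b_0+\delta b_1$ is a strict supersolution. Letting $\delta\to0$ gives $u\leq b_0,$ which is the claim for $j=0.$

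The function $\omega$ varies by a bounded factor on $B_{r/2}(z).$ After enlarging $L,$ the remaining estimates follow from Lemma \ref{lemma:epsreg}.
\end{proof}

\subsection{A gauge at infinity}

\begin{lemma}\label{lemma:gauge}
There is a gauge over $\Omega$ in which $r|A|+r^2|\pd A|\leq C\omega^\kappa.$
\end{lemma}

\begin{proof}
By (\ref{omegaray}), $\Omega$ is a union of half-lines $t\mapsto(y,tx),$ and is diffeomorphic to $\R^m\times S^3\times[0,\infty).$ Parallel transport along these half-lines gives a gauge with $x^aA_a=0.$ Regarding $A$ as an $r$-dependent connection on $\R^m\times S^3,$ we then have $\pd_rA=\iota_{\pd_r}F.$

By Lemma \ref{lemma:kato} and (\ref{omegaray}), this family converges in $C^\infty_{loc}$ as $r\to\infty,$ and the limit is flat. Since $\R^m\times S^3$ is simply connected, an $r$-independent gauge transformation makes the limit zero. In Cartesian coordinates, we obtain
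$$A_i(y,x)=-\int_1^\infty x^bF_{bi}(y,tx)\,dt,\qquad A_a(y,x)=-\int_1^\infty t\,x^bF_{ba}(y,tx)\,dt.$$
The bound on $A$ follows from Lemma \ref{lemma:kato} and (\ref{omegaray}). It implies $|\pd F|\leq|\nabla F|+C|A||F|\leq C\omega^\kappa r^{-3},$ and the bound on $\pd A$ follows by differentiating under the integrals.
\end{proof}

\subsection{Linear estimates}

In this gauge, the curvature is close to a solution of Maxwell's equations whose current is concentrated near the axis.

\begin{prop}\label{prop:decay}
The following estimates hold on $\Omega,$ in the respective cases:
$$(a)\quad|F|\leq Cr^{-3},\qquad\qquad(b)\quad|F|\leq C\LA z\RA^{3\alpha/2}r^{-7/2}.$$
\end{prop}

\begin{proof}
Let $\eta=\chi(2\omega),$ which vanishes outside $\Omega,$ equals $1$ where $\omega\leq1/2,$ and satisfies $|\pd^j\eta|\leq C_jr^{-j}.$ Define smooth $\gothg$-valued forms on $\R^n$ by
$$\Phi=d(\eta A)=\eta F-\tfrac12\eta\,[A\wedge A]+d\eta\wedge A,\qquad J=d^*\Phi.$$
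By (YM), we have $|d^*F|\leq C|A||F|.$ The preceding lemmas therefore give
\begin{equation}\label{current}
|J|\leq C\omega^{2\kappa}r^{-3}\ \text{ on }\Omega,\qquad J=0\ \text{ outside }\Omega.
\end{equation}
Where $\omega\leq1/2,$ we have $|F-\Phi|\leq C\omega^{2\kappa}r^{-2},$ and where $1/2\leq\omega\leq1$ the claims follow from Lemma \ref{lemma:kato}. It therefore suffices to estimate $\Phi.$

Let $\Gamma$ be the Newtonian kernel of $\R^n.$ We claim that
\begin{equation}\label{green}
\Phi_{\mu\nu}=\pd_\mu\Gamma*J_\nu-\pd_\nu\Gamma*J_\mu.
\end{equation}
Note that
\begin{equation}\label{slicekernel}
\int_{\R^m}|z-z'|^{1-n}\,dy'=c\,|x-x'|^{-3}.
\end{equation}
Since $|J|\leq Cr^{-3},$ both sides of (\ref{green}) are $O(r^{-2}).$ Their difference is harmonic, because $d\Phi=0,$ so it vanishes by the mean value property.

In case $(a),$ we obtain from (\ref{current})--(\ref{slicekernel}) that
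$$|\Phi(y,x)|\leq C\int_{|x'|\geq L}|x-x'|^{-3}|x'|^{-21/5}\,dx'\leq Cr^{-3},$$
as desired.

In case $(b),$ the bound (\ref{current}) reads $|J|\leq C\LA z\RA^{3\alpha/2}r^{-9/2},$ and we must use the conservation law $d^*J=0.$ For $t\geq1,$ define the flux
$$f(y,t)=\int_{\R^4}\chi(r/t)J_0(y,x)\,dx.$$
The conservation law gives $\pd_yf=\int\pd_a\left(\chi(r/t)\right)J_a\,dx,$ so
$$|\pd_tf|+|\pd_yf|\leq Ct^{-3/2}(t+|y|)^{3\alpha/2}.$$
We have $f(0,1)=0.$ Let $T=t+|y|,$ and integrate along the polygonal path through $(0,1),$ $(0,T),$ $(y,T),$ and $(y,t).$ Since $\alpha>1/3,$ this yields
\begin{equation}\label{flux}
|f(y,t)|\leq Ct^{-1/2}(t+|y|)^{3\alpha/2}.
\end{equation}

Now fix $z=(y,x)\in\Omega$ and a component of $\Phi(z).$ By (\ref{green}), this component equals $\int K_\mu J_\mu\,dz',$ for a real 1-form $K(z')$ with $|\pd^jK|\leq C|z-z'|^{-4-j}.$ Write $r'=|x'|,$ and set
$$\rho(y')=\tfrac18|z-(y',0)|\geq1,\qquad k_\mu(y')=K_\mu(y',0),\qquad\zeta=\chi(r'/\rho)\,x'^ak_a(y').$$
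Decompose
$$K=d\zeta+\chi(r'/\rho)\,k_0\,dy'+K'.$$
We estimate the three contributions in turn.

The first contribution vanishes, since $d^*J=0.$ The boundary terms in the integration by parts are $O(|y'|^{-7/2+3\alpha/2}),$ and so tend to zero.

For the second, note that $\rho+|y'|\leq C\LA z\RA\rho/r.$ By (\ref{flux}),
$$\int_\R|k_0(y')|\,|f(y',\rho)|\,dy'\leq C\LA z\RA^{3\alpha/2}\int_\R\rho^{-9/2}(\rho/r)^{3\alpha/2}\,dy'\leq C\LA z\RA^{3\alpha/2}r^{-7/2}.$$

For the third, observe that $K'$ vanishes on the axis, and that $|z-z'|$ is comparable to $\rho$ on the support of $\chi(r'/\rho).$ Therefore
$$|K'|\leq C\min\left\{|z-z'|^{-4},\ r'|z-z'|^{-5}\right\}.$$
By the first bound, the ball $|z-z'|\leq r/2$ contributes at most $C\LA z\RA^{3\alpha/2}r^{-7/2}.$ On a shell $D\leq|z-z'|\leq2D,$ with $D\geq r/2,$ we have $\LA z'\RA\leq C\LA z\RA D/r.$ By the second bound, this shell contributes at most
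$$C\left(\frac{\LA z\RA D}{r}\right)^{3\alpha/2}D^{-4}\int_{r'\leq CD}r'^{\,-7/2}\,dx'\leq C\left(\frac{\LA z\RA D}{r}\right)^{3\alpha/2}D^{-7/2}.$$
Summing over dyadic values of $D$ completes the proof.
\end{proof}

\section{Splitting theorems}\label{sec:splitting}

\subsection{Dimension six}

\begin{thm}\label{thm:six}
A Yang-Mills connection on $\R^6$ satisfying \emph{(E)} and \emph{(G)} splits.
\end{thm}

\begin{proof}
By Proposition \ref{prop:decay}$a,$ we have $|F|\leq Cr^{-3}$ for $r\geq L.$ We apply Proposition \ref{prop:liouville} with $t(R)=R^2.$ The integral in (\ref{liouville:tail}) is at most $CR\cdot R^{-2}.$ In (\ref{liouville:moment}), the region $r\leq L$ contributes at most $CR^2,$ by (E), while the region $L\leq r\leq4R^2$ contributes at most $CR^2\log R.$
\end{proof}

\subsection{Moment identities in dimension five}\label{ss:moments}

Proposition \ref{prop:liouville} applies directly only to tubes of width at most about $|y|^{1/2}.$ For wider tubes, we will show that the exponent $\alpha$ improves by itself.

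In this subsection and the next, assume that $n=5$ and that $A$ satisfies (YM), (E), and $(\mathrm G_\alpha),$ with $2/5\leq\alpha<1.$ We work on a half-line $y\geq y_0,$ with $y_0$ large, and write
$$h=h(y)=y^{\alpha-1},$$
so that $yh$ is the width of the tube. By Proposition \ref{prop:decay}$b,$ for each $0\leq j<3$ we have
\begin{equation}\label{tails}
\int_{t\leq r\leq2y}r^j|F|^2\,dx\leq Cy^3h^3t^{j-3}\qquad(t\geq C_0\,yh).
\end{equation}
Using (E) on the region $r\leq C_0\,yh,$ we conclude that
\begin{equation}\label{averages}
\frac1R\int_R^{2R}\!\!\int_{r\leq2y}r^j|F|^2\,dx\,dy\leq C(Rh)^j.
\end{equation}
Here and below, $h$ stands for $h(R)$ in any estimate on $[R,2R].$

Abbreviate $\chi=\chi(r/y),$ and define the following functions of $y,$ by integration over $\R^4$:
\begin{align*}
e&=\int\chi\,q,&M&=\int\chi\,r^2|F|^2,&u&=\int\chi\,r^2q,\\
P&=\int\chi\,S(\pd_y,x),&U&=\int\chi\,r^2S(\pd_y,x),&w&=\int\chi\,Q(x,x).
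\end{align*}
Let $v=M-u=\int\chi\,r^2S_{00}.$ Since $0\leq q\leq2|F|^2,$ we have $|v|\leq M.$

\begin{lemma}\label{lemma:moments}
These functions satisfy
\begin{align}
v'&=2P+O(yh^3)\label{id:v}\\
P'&=e+O(h^3)\label{id:P}\\
U'&=u+2M-2w+O(y^2h^3)\label{id:U}
\end{align}
as well as the inequalities
\begin{gather}
e-\frac{2\alpha}{y}P+\frac{\alpha^2}{y^2}w\geq0\label{positivity}\\
u\leq y^2h^{4/3}e+Cy^2h^{7/3}.\label{upointwise}
\end{gather}
Moreover, the averages of $M,$ $u,$ and $|U|$ over $[R,2R]$ are bounded by
\begin{equation}\label{errors}
CR^2h^2,\qquad CR^2h^{7/3},\qquad CR^3h^{5/2},
\end{equation}
respectively.
\end{lemma}

\begin{proof}
Integrate (\ref{divergence}) in $x,$ for the vector fields $\chi r^2\pd_y,$ $\chi x,$ and $\chi r^2x.$ Using (\ref{trace}) and $S(x,x)=r^2|F|^2-Q(x,x),$ we obtain (\ref{id:v})--(\ref{id:U}). The error terms arise from derivatives of $\chi,$ and are controlled by (\ref{tails}) with $t=y.$

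The inequality (\ref{positivity}) is the integral of $\chi\,Q(X,X)\geq0,$ for $X=\pd_y+\alpha x/y.$ For (\ref{upointwise}), divide the integral defining $u$ at the radius $t=yh^{2/3},$ and apply (\ref{tails}) to the outer part.

The bound on $M$ is (\ref{averages}) with $j=2.$ The bound on $U$ follows from $j=5/2,$ since $r^3\leq CR^{1/2}r^{5/2}$ on the support of $\chi.$ Taking $j=1$ shows that the average of $|P|$ is at most $CRh.$ Integrating (\ref{id:P}) against a cutoff function supported in $[R/2,4R],$ we find that the average of $e$ is at most $Ch.$ The bound on $u$ now follows from (\ref{upointwise}).
\end{proof}

\subsection{Narrowing the tube}

\begin{prop}\label{prop:narrow}
Under the assumptions of \S\ref{ss:moments}, $A$ satisfies $(\mathrm G_{\alpha'}),$ where
$$1-\alpha'=\tfrac{13}{12}(1-\alpha).$$
\end{prop}

\begin{proof}
We first improve the bound on the average of $M.$ Let $\phi\geq0$ be a smooth function with compact support in $(y_0,\infty),$ and write
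$$\Lambda\phi=\tfrac12\phi''+\alpha\left(\frac\phi y\right)'+\alpha^2\frac{\phi}{y^2},\qquad\|\phi\|_R=\sup_{[R,2R]}\left(|\phi|+y|\phi'|+y^2|\phi''|\right).$$
Multiply (\ref{positivity}) by $\phi$ and integrate. We eliminate $e,$ $P,$ and $w$ using (\ref{id:P}), (\ref{id:v}), and (\ref{id:U}), integrate by parts, and replace $v$ by $M-u.$ The terms containing $u$ and $U$ are estimated by (\ref{errors}). The result is
\begin{equation}\label{weighted}
0\leq\int(\Lambda\phi)\,M\,dy+C\sum_{R=2^ky_0}R\,h^{7/3}\|\phi\|_R.
\end{equation}

For $T\geq1,$ consider the weight
$$W=y^{-1}h^{-9/4}\left(1+\frac yT\right)^{-(1-\alpha)/2}.$$
Its logarithmic derivative $g=yW'/W$ is decreasing, and has the form $g=1-2\alpha+\epsilon,$ with $|\epsilon|\leq(1-\alpha)/4.$ Hence
\begin{align*}
\frac{y^2\Lambda W}{W}&=\tfrac12\left(g^2-g+yg'\right)+\alpha(g-1)+\alpha^2\\
&=-\alpha(1-\alpha)+\epsilon\left(\tfrac12-\alpha\right)+\tfrac12\epsilon^2+\tfrac12yg'\ \leq\ -\tfrac15(1-\alpha),
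\end{align*}
where we have used $\alpha\geq2/5.$

Apply (\ref{weighted}) to the product of $W$ with a cutoff function which equals $1$ on $[2y_0,T']$ and is supported in $(y_0,2T').$ The sum on the right is at most $C\sum h^{1/12},$ which is finite and independent of $T$ and $T'.$ The contribution of $[y_0,2y_0]$ to the integral is also uniformly bounded. For fixed $T,$ we have $W\leq C_T\,y^{-1}h^{-7/4},$ so by (\ref{errors}) the contribution of $[T',2T']$ is $O(h(T')^{1/4}).$ Letting $T'\to\infty$ and then $T\to\infty,$ we obtain
$$\int^\infty y^{-3}h^{-9/4}M\,dy<\infty.$$
In particular, the averages of $M$ and $|v|$ over $[R,2R]$ are at most $CR^2h^{9/4}.$

Next, we pass to pointwise bounds. By (\ref{id:v}), the average of $P$ against a standard bump function supported in $[2R,4R],$ or in $[R/2,R],$ is $O(Rh^{9/4}).$ By (\ref{id:P}), we have $P'\geq-Ch^3.$ The values of $P$ on $[R,2R]$ therefore lie between these two averages, up to an error $CRh^3.$ Using (\ref{id:v}) once more, we conclude that
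\begin{equation}\label{pointwise}
|P|\leq Cyh^{9/4},\qquad|v|\leq Cy^2h^{9/4}.
\end{equation}

Finally, let $z=(y,x),$ with $y$ large and
$$y^{\alpha'}=yh^{13/12}\leq r\leq y/4.$$
Write $I=[y-r/2,y+r/2].$ By (\ref{id:P}) and (\ref{pointwise}), the average of $e$ over $I$ is at most $Cyh^{9/4}/r\leq Ch.$ By (\ref{upointwise}) and (\ref{pointwise}), the average of $M=v+u$ over $I$ is then at most $Cy^2h^{9/4}.$ Since $\chi=1$ on $B_{r/2}(z),$ we have
$$\frac1r\int_{B_{r/2}(z)}|F|^2\leq\frac4{r^3}\int_IM\leq\frac{Cy^2h^{9/4}}{r^2}\leq Ch^{1/12}.$$
Lemma \ref{lemma:epsreg} now shows that $r^2|F(z)|\to0$ as $y\to\infty$ in this region. The same argument applies as $y\to-\infty.$ In the remaining region $r\geq|y|/4,$ we have $r^2|F|\to0$ as $r\to\infty$ by $(\mathrm G_\alpha).$ This proves $(\mathrm G_{\alpha'}).$
\end{proof}

\begin{thm}\label{thm:five}
A Yang-Mills connection on $\R^5$ satisfying \emph{(E)} and $(\mathrm G_\alpha),$ for some $0\leq\alpha<1,$ splits.
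\end{thm}

\begin{proof}
The condition $(\mathrm G_\alpha)$ becomes weaker as $\alpha$ increases. After applying Proposition \ref{prop:narrow} finitely many times, we may therefore assume that $\alpha=2/5.$

We apply Proposition \ref{prop:liouville} with $t(R)=R.$ For large $r\geq|y|,$ Proposition \ref{prop:decay}$b$ gives $|F|^2\leq Cr^{-29/5}.$ Hence the integrability assumption holds, and the integral in (\ref{liouville:tail}) is $O(R^{-4/5}).$ By (\ref{averages}), and its counterpart for negative $y,$ the integral in (\ref{liouville:moment}) is $O(R^{9/5}).$
\end{proof}

Theorems \ref{thm:intro1} and \ref{thm:intro3} are now proved.

\begin{cor}\label{cor:bpst}
In the setting of Theorem \ref{thm:six} or Theorem \ref{thm:five}, assume that $G=\rSU(2),$ and that $\lim_{R\to\infty}R^{4-n}\int_{B_R}|F|^2$ is the same as for the pullback of the basic instanton. Then $A$ is the pullback of an instanton of charge $\pm1.$
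\end{cor}

\begin{proof}
The connection $A$ is pulled back from a solution on $\R^4$ with the energy of one instanton, which extends over $S^4.$ By the gap theorem of Gursky, Kelleher, and Streets \cite{GKS}, an $\rSU(2)$ Yang-Mills connection on $S^4$ which is neither self-dual nor anti-self-dual has at least twice this energy.
\end{proof}

\begin{rmk}\label{rmk:alphaone}
Theorem \ref{thm:five} fails for $\alpha=1.$ Choose two distinct lines through the origin in $\R^5,$ neither perpendicular to the $y$-axis, and pull back the basic instanton by the orthogonal projection along each of them. The direct sum is a Yang-Mills connection with group $\rSU(2)\times\rSU(2).$ It satisfies (E) and $(\mathrm G_1),$ but does not split.
\end{rmk}

\section{Counterexamples in dimension nine}\label{sec:counter}

\subsection{The Jacobi operator}

Let $B$ be a Yang-Mills connection of finite energy on $\R^4.$ Since $B$ extends over $S^4,$ we have $|\nabla^jF_B|\leq C_j\LA x\RA^{-4-j}.$ We work in the radial gauge centered at the origin, in which $B$ and all of its derivatives are bounded. The second variation of the energy at $B$ is
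$$\mathcal J(a)=\int_{\R^4}|D_Ba|^2+\LA F_B,[a\wedge a]\RA.$$

\begin{defn}
We say that $B$ is \emph{unstable} if $\mathcal J(a)<0$ for some smooth $\gothg$-valued 1-form $a$ with compact support.
\end{defn}

By the theorem of Bourguignon and Lawson \cite{BL}, a weakly stable $\rSU(2)$ Yang-Mills connection on $S^4$ is self-dual or anti-self-dual. The form $\mathcal J$ is conformally invariant, and a smooth form on $S^4$ is a limit in $H^1$ of forms vanishing near a given point. Hence every other $\rSU(2)$ solution is unstable in the above sense. Such solutions exist by \cite{SSU}.

Fix an unstable solution $B,$ and denote its pullback to $\R^5\times\R^4$ by the same letter. For a $\gothg$-valued 1-form $a$ on $\R^9,$ let $A=B+a.$ We shall solve the gauge-fixed equation
\begin{equation}\label{gaugefixed}
D_A^*F_A+D_AD_B^*a=0.
\end{equation}
Writing $\nabla=\nabla_B,$ this has the form
\begin{equation}\label{semilinear}
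(-\Delta_y+\cL)a=N(a),\qquad(\cL a)_\nu=-\nabla_b\nabla_ba_\nu+2\left[(F_B)_{b\nu},a_b\right].
\end{equation}
Here $N(a)$ is the sum of a term bilinear in $a$ and $\nabla a$ and a term cubic in $a,$ both with constant coefficients.

We regard $\cL$ as a self-adjoint operator on $L^2(\R^4;\R^9\otimes\gothg).$ It preserves the decomposition into $dx$ and $dy$ components, and is nonnegative on the latter. For a large constant $K,$ the norm $\|(\cL+K)^{j/2}a\|_{L^2}$ is equivalent to that of $H^j=H^j(\R^4),$ and we use it below.

\begin{lemma}\label{lemma:spectrum}
The spectral projection $\Pi$ of $\cL$ onto $(-\infty,0)$ is nonzero and has finite rank. Its range consists of forms with only $dx$ components, lying in every $H^j.$
\end{lemma}

\begin{proof}
The Kato and Hardy inequalities give $\int|a|^2/|x|^2\leq\int|\nabla a|^2.$ Since $|x|^2|F_B|\to0,$ the zeroth-order part of $\cL$ is a compact perturbation of the quadratic form $\|\nabla a\|_{L^2}^2.$ Hence $\cL$ has finite index, and $\Pi$ has finite rank. The description of its range follows from elliptic regularity.

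For a form with only $dx$ components, we have $\LA\cL a,a\RA=\mathcal J(a)+\|D_B^*a\|_{L^2}^2.$ Choose $a$ with compact support and $\mathcal J(a)<0.$ For $\delta>0,$ let
$$\xi=(D_B^*D_B+\delta)^{-1}D_B^*a,\qquad a_\delta=a-D_B\xi.$$
Since $B$ is a Yang-Mills connection, gauge invariance implies $\mathcal J(a_\delta)=\mathcal J(a).$ Also $D_B^*a_\delta=\delta\xi.$ This tends to zero in $L^2$ as $\delta\to0,$ by the spectral theorem, because $D_B^*D_B$ has no kernel in $L^2.$ Thus $\LA\cL a_\delta,a_\delta\RA<0$ for small $\delta.$
\end{proof}

\subsection{The linear equation}

Let $\mathcal X$ and $\mathcal Y$ be the Banach spaces of $\rO(5)$-invariant $\gothg$-valued 1-forms
$$a\in C(\R^5;H^4)\cap C^1(\R^5;H^3),\qquad f\in C(\R^5;H^3),$$
for which the norms
$$\|a\|_{\mathcal X}=\sup_y\,\LA y\RA^2\left(\|a\|_{H^4}+\|\pd_ya\|_{H^3}\right),\qquad\|f\|_{\mathcal Y}=\sup_y\,\LA y\RA^4\|f\|_{H^3}$$
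are finite. Since $H^3(\R^4)$ is an algebra, for $a,a'$ in the unit ball of $\mathcal X$ we have
\begin{equation}\label{quadratic}
\|N(a)-N(a')\|_{\mathcal Y}\leq C\left(\|a\|_{\mathcal X}+\|a'\|_{\mathcal X}\right)\|a-a'\|_{\mathcal X}.
\end{equation}

\begin{lemma}\label{lemma:inverse}
There is a bounded linear map $\mathcal T:\mathcal Y\to\mathcal X$ with $(-\Delta_y+\cL)\mathcal Tf=f$ in the sense of distributions. Moreover, $\mathcal X$ contains a solution of the homogeneous equation of the form
$$a_0=\varphi(|y|)\,\psi(x),$$
where $\varphi$ is non-constant and $\psi\neq0$ has only $dx$ components.
\end{lemma}

\begin{proof}
We treat $(1-\Pi)f$ and $\Pi f$ separately. Let $p_t$ be the heat kernel of $\R^5,$ and set
$$\mathcal T_+f(y)=\int_0^\infty\!\!\int_{\R^5}p_t(y')\,e^{-t\cL}(1-\Pi)f(y-y')\,dy'\,dt.$$
By the spectral theorem, $e^{-t\cL}(1-\Pi)$ has norm at most $1$ on $H^3,$ and at most $C(1+t^{-1/2})$ from $H^3$ to $H^4.$ Moreover,
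$$\int_0^\infty\left((1+t^{-1/2})\,p_t(y)+|\pd p_t(y)|\right)dt\leq C\left(|y|^{-3}+|y|^{-4}\right).$$
On $\R^5,$ the convolution of the right-hand side with $\LA y\RA^{-4}$ is $O(\LA y\RA^{-2}).$ Hence $\mathcal T_+$ is bounded from $\mathcal Y$ to $\mathcal X,$ and $(-\Delta_y+\cL)\mathcal T_+f=(1-\Pi)f.$

Next, expand $\Pi f$ in a basis of eigenforms of $\cL.$ These have only $dx$ components, so the coefficients are functions of $s=|y|.$ For an eigenvalue $-k^2,$ we must solve
\begin{equation}\label{helmholtz}
u''+\frac4su'+k^2u=-g,\qquad|g|\leq\LA s\RA^{-4}.
\end{equation}
Take the solution with $u(0)=0,$ which is determined by the Volterra equation
$$u'(s)=-s^{-4}\int_0^s\sigma^4\left(k^2u+g\right)d\sigma.$$
It depends linearly on $g$ and is bounded in $C^1([0,1]).$ For $s\geq1,$ the function $U=s^2u$ satisfies
$$U''+k^2U=2s^{-2}U-s^2g.$$
Both $s^{-2}$ and $s^2g$ are integrable on $[1,\infty),$ so $|U|+|U'|\leq C$ by Gronwall's inequality. Therefore $|u|+|u'|\leq C\LA s\RA^{-2}.$ This defines $\mathcal T$ on $\Pi f.$

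Finally, let $\psi$ be an eigenform with negative eigenvalue, and let $\varphi$ be the regular solution of (\ref{helmholtz}) with $g=0$ and $\varphi(0)=1.$ It obeys the same decay estimate.
\end{proof}

\subsection{The nonlinear equation}

\begin{thm}\label{thm:counter}
Let $B$ be an unstable Yang-Mills connection of finite energy on $\R^4.$ For each sufficiently small $\varepsilon\neq0,$ there is a smooth Yang-Mills connection $A=B+a$ on $\R^5\times\R^4$ with
\begin{equation}\label{expansion}
\|a-\varepsilon a_0\|_{\mathcal X}\leq C\varepsilon^2.
\end{equation}
It satisfies \emph{(E)} and \emph{(G)}, and $\iota_XF_A\not\equiv0$ for every nonzero constant vector $X.$ In particular, $A$ does not split.
\end{thm}

\begin{proof}
By (\ref{quadratic}) and Lemma \ref{lemma:inverse}, the map
$$a\longmapsto\varepsilon a_0+\mathcal TN(a)$$
is a contraction of a ball of radius $C|\varepsilon|$ in $\mathcal X.$ Its fixed point solves (\ref{semilinear}) and satisfies (\ref{expansion}). Since $H^3(\R^4)\subset C^0,$ the form $a$ is of class $C^1$ on $\R^9,$ and is therefore smooth by elliptic regularity.

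To see that $A$ solves (YM), let $\xi=D_B^*a.$ Applying $D_A^*$ to (\ref{gaugefixed}) and using the identity $D_A^*D_A^*F_A=0,$ we obtain $D_A^*D_A\xi=0.$ Thus $|\xi|^2$ is subharmonic. The map $y\mapsto\xi(y,\cdot)$ is continuous into $H^3$ and tends to zero at infinity, so $\xi$ tends to zero at infinity in $\R^9.$ By the maximum principle, $\xi\equiv0,$ and (\ref{gaugefixed}) reduces to (YM).

Similarly, the map $y\mapsto F_A(y,\cdot)$ is continuous into $L^2(\R^4),$ and tends to $F_B$ as $|y|\to\infty.$ Its image is therefore precompact, so that
$$\sup_y\int_{\R^4}|F_A|^2\,dx<\infty,\qquad\lim_{t\to\infty}\ \sup_y\int_{r\geq t}|F_A|^2\,dx=0.$$
The first statement implies (E). The second implies that $r^{-5}\int_{B_{r/2}(z)}|F_A|^2\to0$ as $r\to\infty,$ uniformly in $y.$ Hence (G) follows from Lemma \ref{lemma:epsreg}.

Lastly, the constant vectors $X$ with $\iota_XF_A\equiv0$ form an $\rO(5)$-invariant subspace of $\R^5\oplus\R^4.$ By (\ref{expansion}), we have
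$$(F_A)_{ib}=\varepsilon\,(\pd_i\varphi)\,\psi_b+O(\varepsilon^2),$$
so for small $\varepsilon$ this subspace does not contain $\R^5.$ It is therefore contained in $\R^4.$ If it contained a vector $X\neq0,$ then letting $|y|\to\infty$ would give $\iota_XF_B=0.$ By the Bianchi identity, $|F_B|$ would be constant along lines parallel to $X.$ Since its energy is finite, $B$ would be flat, contrary to instability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro2}]
Apply Theorem \ref{thm:counter} to an $\rSU(2)$ solution $B$ which is neither self-dual nor anti-self-dual. This proves the case $n=9.$ For $n>9,$ pull back the resulting connection to $\R^{n-9}\times\R^5\times\R^4.$ The pullback still satisfies (E) and (G), and does not split.
\end{proof}

\begin{rmk}
The following heuristic, which is not used above, indicates where the threshold for this construction should lie. A spherical wave on $\R^m$ carries an excess $\int q\,dx$ of order $|y|^{1-m}.$ Up to lower-order terms, this is half the Laplacian of the second moment $\int r^2|F|^2\,dx,$ which can then remain bounded only if $m\geq4.$ A more careful construction along the same lines might therefore reach dimension eight, but a counterexample in dimension seven would require a different mechanism.
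\end{rmk}

\begin{thebibliography}{99}

\bibitem{AC} L. Ambrosio and X. Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{BBG} M. Barlow, R. Bass, and C. Gui, \emph{The Liouville property and a conjecture of De Giorgi}, Comm. Pure Appl. Math. \textbf{53} (2000).

\bibitem{BHM} H. Berestycki, F. Hamel, and R. Monneau, \emph{One-dimensional symmetry of bounded entire solutions of some elliptic equations}, Duke Math. J. \textbf{103} (2000).

\bibitem{BL} J.-P. Bourguignon and H. B. Lawson, \emph{Stability and isolation phenomena for Yang-Mills fields}, Comm. Math. Phys. \textbf{79} (1981).

\bibitem{Brendle} S. Brendle, \emph{On the construction of solutions to the Yang-Mills equations in higher dimensions}, preprint (2003).

\bibitem{Dancer} E. N. Dancer, \emph{New solutions of equations on $\R^n$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{30} (2001).

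\bibitem{DHP} G. De Philippis, A. Halavati, and A. Pigati, \emph{Decay of excess for the abelian Higgs model}, arXiv:2405.13953.

\bibitem{Deser} S. Deser, \emph{Absence of static solutions in source-free Yang-Mills theory}, Phys. Lett. B \textbf{64} (1976).

\bibitem{Farina} A. Farina, \emph{Symmetry for solutions of semilinear elliptic equations in $\R^N$ and related conjectures}, Ricerche Mat. \textbf{48} (1999).

\bibitem{GKS} M. Gursky, C. Kelleher, and J. Streets, \emph{A conformally invariant gap theorem in Yang-Mills theory}, Comm. Math. Phys. \textbf{361} (2018).

\bibitem{Gutierrez} S. Guti\'errez, \emph{Non trivial $L^q$ solutions to the Ginzburg-Landau equation}, Math. Ann. \textbf{328} (2004).

\bibitem{Karp} L. Karp, \emph{Subharmonic functions on real and complex manifolds}, Math. Z. \textbf{179} (1982).

\bibitem{Li} Y. Li, \emph{Bubbling phenomenon for Hermitian Yang-Mills connections}, Int. Math. Res. Not. (2021).

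\bibitem{NV} A. Naber and D. Valtorta, \emph{Energy identity for stationary Yang Mills}, Invent. Math. \textbf{216} (2019).

\bibitem{Nakajima} H. Nakajima, \emph{Compactness of the moduli space of Yang-Mills connections in higher dimensions}, J. Math. Soc. Japan \textbf{40} (1988).

\bibitem{Price} P. Price, \emph{A monotonicity formula for Yang-Mills fields}, Manuscripta Math. \textbf{43} (1983).

\bibitem{Rade} J. R\aa de, \emph{Decay estimates for Yang-Mills fields: two new proofs}, in Global Analysis in Modern Mathematics, Publish or Perish, 1993.

\bibitem{Savin} O. Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. \textbf{169} (2009).

\bibitem{SSU} L. Sibner, R. Sibner, and K. Uhlenbeck, \emph{Solutions to Yang-Mills equations that are not self-dual}, Proc. Natl. Acad. Sci. USA \textbf{86} (1989).

\bibitem{Tian} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. \textbf{151} (2000).

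\bibitem{Uhlenbeck} K. Uhlenbeck, \emph{Removable singularities in Yang-Mills fields}, Comm. Math. Phys. \textbf{83} (1982).

\bibitem{Waldron} A. Waldron, \emph{Long-time existence for Yang-Mills flow}, Invent. Math. \textbf{217} (2019).

\end{thebibliography}

\end{document}
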